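\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{}{,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{comment}[theorem]{Comment}
\newtheorem{example}[theorem]{Example}

\newcommand\eoe{\hfill$\diamond$}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\NN{\mathbb N}
\newcommand\ab{^{\mathrm{ab}}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\lev{lev}
\DeclareMathOperator\Lor{Lor}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
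\renewcommand\labelenumi{(\theenumi)}

\title{Higman's embedding theorem for orderable groups\\ and regular entailment relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Higman's embedding theorem for groups that admit a two-sided linear order: a finitely generated group embeds into a finitely presented orderable group if and only if it is orderable and recursively presented. In particular, one finitely presented orderable group contains all recursively presented orderable groups. The orders can be controlled as well. Every nonempty recursively axiomatised set of linear orders on a recursively presented group is obtained by restricting those linear orders of a finitely presented overgroup in which two given elements are positive. We apply this to Lorenzen's theory of regular, i.e.\ representable, lattice-ordered groups. On a finitely generated group with solvable word problem, we characterise the antisymmetric entailment relations induced by a finitely presented ordered group. We also show that a finitely generated regular lattice-ordered group with solvable word problem embeds into a finitely presented one if and only if the group words in its generators have only finitely many polars. Thus Higman's theorem fails in this variety.
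\end{abstract}

\section*{Introduction}

Throughout, groups are written multiplicatively and may be noncommutative. Orders and preorders on a group are invariant under multiplication on both sides, and are partial unless they are called linear. A group is \emph{orderable} if it has a linear order. We write $a^x=x^{-1}ax$ and $[x,y]=xyx^{-1}y^{-1}$. A group is \emph{recursively presented} if it is given by a finite or infinite sequence of generators and a recursively enumerable set of relations.

Paul \citet{Lor50,Lor53} attaches a lattice-ordered group, or \emph{$\ell$-group}, to an ordered group by allowing case distinctions on the signs of its elements. \citet{CLN19} analyse this construction through regular entailment relations, and they determine its outcome for a commutative group: $a_1\wedge\dots\wedge a_k\leq b_1\vee\dots\vee b_l$ holds exactly when, for some $n\geq1$, a product of $n$ factors taken among the $a_i$ lies below a product of $n$ factors taken among the $b_j$. For a finitely presented commutative ordered group, everything is therefore governed by one rational polyhedral cone.

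Lorenzen devised his method with noncommutative groups in view. It remains valid for them, but comes with no comparable description \citep[see][\S~7]{CLN21}. This article asks what a finite presentation can generate in that setting.

\subsection*{Higman's theorem and linear orders}

For groups without an order, Graham \citet{Hig61} gives the answer: the finitely generated subgroups of finitely presented groups are the recursively presented ones. The counterpart for arbitrary $\ell$-groups is due to \citet{Gla06}, and that for one-sided orders to \citet{BG09}. For two-sided orders, no such theorem seems to have been known. The difficulty is that amalgams and HNN extensions of orderable groups need not be orderable. The mere existence of a finitely presented orderable group with unsolvable word problem is Problem~3.29 of \citet{BGKM09}; its solution by \citet{BG12} is the closest earlier result. We prove the following (Theorem~\ref{higman}).

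\begin{theorem*}
A finitely generated group embeds into a finitely presented orderable group if and only if it is orderable and recursively presented. The embedding may be chosen so that all its linear orders extend.
\end{theorem*}

Our main theorem, Theorem~\ref{main}, goes further and prescribes which orders extend: a recursively enumerable list of conditions ``one of $a_1,\dots,a_k$ is $>1$'' can be replaced by finitely many equations and two inequalities. Theorems~\ref{entail} and~\ref{polars} draw the consequences for Lorenzen's $\ell$-groups.

\subsection*{Outline of the article}

Section~\ref{s1} provides a criterion for ordering an amalgam or an HNN extension. Section~\ref{s2} proves the theorem above by performing Higman's rope trick twice. Section~\ref{s3} shows that the positivity of any number of elements can be derived, by equations, from that of two elements. Section~\ref{s4} combines these results, and Section~\ref{s5} applies them to entailment relations and $\ell$-groups.

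The proofs are carried out in classical mathematics and use the axiom of choice.

\section{Linear orders and relatively convex subgroups}\label{s1}

\subsection{Linear preorders and their refinements}

A linear preorder $\preccurlyeq$ on a group amounts to a morphism onto a linearly ordered group, whose kernel we call the \emph{kernel} of $\preccurlyeq$. We say that $\preccurlyeq'$ \emph{refines} $\preccurlyeq$ if $x\succ1$ implies $x\succ'1$.

In the \emph{lexicographic product} of a well-ordered family of linear preorders, the sign of $x$ is given by the first member whose kernel does not contain~$x$. This is a linear preorder which refines the first member, and its kernel is the intersection of the kernels. An element that is $\succcurlyeq1$ in every member remains so in the product.

\begin{lemma}\label{natural}
Let $G^\natural$ be the quotient of a group $G$ by the intersection of the kernels of its linear preorders. Then $G^\natural$ is orderable, and every linear preorder on $G$ is refined by one that comes from a linear order on $G^\natural$. If $G$ is recursively presented, so is $G^\natural$.
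\end{lemma}

\begin{proof}
Well-order all linear preorders, beginning with the given one, and form their lexicographic product. A word $w$ is trivial in $G^\natural$ exactly when $w=1$ follows from the relations of $G$ in the first-order theory of linearly ordered groups. By the completeness theorem, these words can be enumerated.
\end{proof}

\subsection{Relatively convex subgroups}

\begin{definition}
A subgroup $C$ of a group $K$ is \emph{relatively convex} if the set $K/C$ has a linear order invariant under the left action of $K$. The group $K$ is \emph{left-orderable} if its trivial subgroup is relatively convex.
\end{definition}

The following facts are well known \citep[see][]{ADS18}, and we shall often use them tacitly.

\begin{lemma}\label{convex}
\leavevmode
\begin{enumerate}
\item If $C$ is relatively convex in $D$ and $D$ is relatively convex in $K$, then $C$ is relatively convex in $K$.
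\item The preimage of a relatively convex subgroup under a morphism is relatively convex.
\item A retract of an orderable group is relatively convex.
\end{enumerate}
In particular, an extension of left-orderable groups is left-orderable.
\end{lemma}

\begin{proof}
(1) Compare two cosets first by their images in $K/D$. Order each fibre $kD/C$ by transport from $D/C$; the result does not depend on the choice of~$k$.

(2) For $f\colon K'\to K$, the set $K'/f^{-1}(C)$ embeds equivariantly into $K/C$.

(3) If $K=N\rtimes C$, then $K/C$ identifies with $N$, on which $nc$ acts by the increasing map $x\mapsto ncxc^{-1}$.
\end{proof}

\subsection{Lifting a linear order along a free kernel}

We need three classical results.
\begin{itemize}
\item[(V)] A free product of orderable groups is orderable \citep{Vin49}. In particular, free groups are orderable.
\item[(K)] Let a group $D$ act on a tree $T$ without inversion and with trivial edge stabilisers. Lift any maximal subtree of $D\backslash T$ to $T$. Then $D$ is the free product of the stabilisers of the vertices of this lift and of a free group isomorphic to $\pi_1(D\backslash T)$. If $D$ is generated by its vertex stabilisers, then $D\backslash T$ is a tree \citep[I, \S~5]{Ser80}.
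\item[(M)] The lower central series $(N_k)$ of a free group $N$ has trivial intersection, and $N_k/N_{k+1}$ embeds into $(N\ab)^{\otimes k}$, compatibly with all automorphisms of $N$ \citep[Chapter~5]{MKS66}.
\end{itemize}

\begin{lemma}\label{magnus}
Let a group $\Gamma$ act on a free group $N$. Suppose that $N\ab$ embeds into a $\Gamma$-module having a linearly ordered $\ZZ$-basis $E$, on which every $\gamma\in\Gamma$ acts by
\[
e\longmapsto\xi_\gamma(e)+(\text{a combination of basis elements smaller than }\xi_\gamma(e)),
\]
where $\xi_\gamma\colon E\to E$ is strictly increasing. Then $N$ has a $\Gamma$-invariant linear order.
\end{lemma}

\begin{proof}
The $k$th tensor power of the module satisfies the same hypothesis for the lexicographically ordered basis $E^k$. Hence $\Gamma$ preserves the leading coefficient of each of its elements. This tensor power contains $N_k/N_{k+1}$ by~(M). Declare $x\in N_k\setminus N_{k+1}$ to be $>1$ when its leading coefficient is positive. Since inner automorphisms act trivially on $N_k/N_{k+1}$, this defines a linear order on $N$, and it is $\Gamma$-invariant.
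\end{proof}

\begin{lemma}\label{tree}
Let $\Gamma$ be an amalgam or an HNN extension with edge group $C$, and let $\psi\colon\Gamma\to W$ be a morphism that is injective on the vertex groups. Then $\ker\psi$ is free. If $W$ is linearly ordered and $\psi(C)$ is relatively convex in $W$, then $\Gamma$ has a linear order that refines the preorder induced by $\psi$.
\end{lemma}

\begin{proof}
The group $N=\ker\psi$ acts freely on the Bass--Serre tree $T$, so that it is the fundamental group of the graph $N\backslash T$. The edges of this graph, with the orientation inherited from $T$, form the $\Gamma$-set $E=\Gamma/NC\subseteq W/\psi(C)$. Under the additional hypothesis, $E$ has an invariant linear order.

Choose a vertex $o$ and send $n\in N$ to the image in $\ZZ[E]$ of the path from $o$ to $no$. This identifies $N\ab$ with $H_1(N\backslash T)\subseteq\ZZ[E]$. The map does not depend on $o$, and hence is $\Gamma$-equivariant. By Lemma~\ref{magnus}, $N$ has a linear order invariant under conjugation by $\Gamma$. Declare $x>1$ if $\psi(x)>1$, or if $x\in N$ and $x>1$ in~$N$.
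\end{proof}

\begin{comment}
For a double $A*_CA$ and its folding map onto $A$, Lemma~\ref{tree} gives back a criterion of \citet{Ber90}. Orders of the kind used in Lemma~\ref{magnus} go back to the classical proof that free groups are orderable.\eoe
\end{comment}

\section{Higman's theorem for orderable groups}\label{s2}

In this section, $G$ is an orderable group, $F$ is the free group on a finite set $S$, and $\pi\colon F\to G$ is a surjection with kernel $N$. We suppose that $G$ is a subgroup of a finitely presented group $Q$, on which no order is assumed.

\subsection{An orderable cover with finitely generated kernel}

\begin{lemma}\label{cover}
There is a finitely presented orderable group $K_0$ containing $F$ as a relatively convex subgroup, together with a surjection $\theta\colon K_0\to Q$ that extends $\pi$ and has a finitely generated kernel $P$.
\end{lemma}

\begin{proof}
Take a finite presentation $Q=\langle Y\mid R\rangle$ with $S\subseteq Y$, and let $E$ be the free group on $Y$ and a new letter $z$. Let $\Phi$ be the free group on letters $\alpha_y$ ($y\in Y$) and $\beta_r$ ($r\in R$). Make it act on $E$ by fixing $Y$ and by
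\[
\alpha_y(z)=y^{-1}zy,\qquad\beta_r(z)=zr.
\]
The group $K_0=E\rtimes\Phi$ is finitely presented, and killing $z$ and $\Phi$ defines a surjection $\theta\colon K_0\to Q$.

The subgroup $P=\langle z,\Phi\rangle$ is normal, because each $y\in Y$ commutes with $\Phi$ and $y^{\mp1}zy^{\pm1}=\alpha_y^{\pm1}(z)\in P$. It contains each $r=z^{-1}\beta_r(z)$. Therefore $P=\ker\theta$.

Order the basis $Y\cup\{z\}$ of $E\ab$ so that $z$ is greatest. Lemma~\ref{magnus} yields a $\Phi$-invariant linear order on $E$, and so $K_0$ is orderable. Finally, $F$ is a retract of $E$, and $E$ is relatively convex because $K_0/E$ is free.
\end{proof}

\subsection{The double of the cover}

Let $K=K_0*_PK_0$; this group is finitely presented. As $F\cap P=N$, the two copies of $F$ generate a subgroup $L=F*_NF$ of $K$.

\begin{proposition}\label{double}
The group $K$ is left-orderable. If $G$ is relatively convex in $Q$, then $K$ is orderable and $L$ is relatively convex in $K$.
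\end{proposition}

\begin{proof}
The folding map $\psi\colon K\to K_0$ has a free kernel by Lemma~\ref{tree}, which proves the first assertion. Suppose now that $G$ is relatively convex in $Q$. Then $Q$ is left-orderable, so that $P$ is relatively convex in $K_0$ and $K$ is orderable by Lemma~\ref{tree}.

\emph{The subgroup $G*G$ is relatively convex in $Q*Q$.} The subgroup $G\times G$ is relatively convex in $Q\times Q$, and hence so is its preimage $D$ in $Q*Q$. Let $D$ act on the Bass--Serre tree of $Q*Q$. Its vertex stabilisers embed into $G\times G$, so that $D$ is orderable by (K) and~(V). The ends of the base edge lie in different orbits, and their stabilisers are the two copies of $G$. Applying (K) with a lift that contains this edge, we see that $G*G$ is a free factor of $D$, hence a retract.

\emph{The subgroup $L$ is relatively convex in $K$.} The subgroup $P$ is normal in $K$ with quotient $Q*Q$, and the preimage of $G*G$ is $PL$. Thus $PL$ is relatively convex in $K$. It remains to observe that $L=PL\cap\psi^{-1}(F)$, which is relatively convex in $PL$. Indeed, if $x\in P$, $l\in L$, and $\psi(xl)\in F$, then $\psi(x)\in P\cap F=N$, so that $x\in L$.
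\end{proof}

\subsection{Ordering the rope trick}

Let $\varphi\colon L\to G$ be equal to $\pi$ on the first copy of $F$ and trivial on the second. Following \citet{Hig61}, consider the HNN extension
\[
\Gamma=\bigl\langle K\times G,\ s\bigm| s^{-1}ls=l\,\varphi(l)\text{ for }l\in L\bigr\rangle.
\]

\begin{proposition}\label{rope}
\leavevmode
\begin{enumerate}
\item The group $\Gamma$ is finitely presented.
\item The subgroup $G$ is relatively convex in $\Gamma$.
\item If $G$ is relatively convex in $Q$, then every linear order on $G$ extends to a linear order on $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Add to a finite presentation of $K$ the generators $S$ and $s$, the relations stating that $S$ commutes with the generators of $K$, and the relations $s^{-1}ls=l\varphi(l)$ for the $2|S|$ generators $l$ of $L$. For a word $w\in N$, let $w_1,w_2$ be its two copies in $K$. These relations imply $s^{-1}w_1s=w_1w$, $s^{-1}w_2s=w_2$, and $w_1=w_2$. So they imply $w=1$, and therefore they present $\Gamma$.

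(2) Let $D$ be the normal closure of $G$. Then
\[
\Delta=\Gamma/D=\langle K,s\mid s^{-1}ls=l\text{ for }l\in L\rangle.
\]
The retraction $\Delta\to K$ that kills $s$ has a free kernel. Hence $\Delta$ is left-orderable and $D$ is relatively convex in $\Gamma$.

We have $D\cap(K\times G)=G$ and $D\cap L=1$. Thus $D$ acts on the Bass--Serre tree of $\Gamma$ with trivial edge stabilisers. Its vertex stabilisers are the conjugates of $G$, and they generate it. Its orbits of vertices are indexed by
\[
V=\Gamma/DK=\Delta/K.
\]
By (K), $D$ is a free product of conjugates of $G$ indexed by $V$, one of which is $G$ itself. So $D$ is orderable and has $G$ as a retract, which proves~(2).

(3) By Proposition~\ref{double}, $K$ is orderable and $L$ is relatively convex in $K$. Lemma~\ref{tree}, applied to the retraction $\Delta\to K$, shows that $\Delta$ is orderable. Hence $K$, and then $L$, are relatively convex in $\Delta$. Fix a linear order on the group $\Delta$, an invariant linear order on the set $V$, and any linear order on $G$.

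Let $\rho\colon D\to G$ be the retraction that kills the other free factors. It kills $\gamma G\gamma^{-1}$ for every $\gamma\notin DK$, since this subgroup is conjugate in $D$ to one of them. For $k\in K$ and $x\in D$ we have $\rho(k^{-1}xk)=\rho(x)$, because this holds on each free factor.

Choose a representative $\gamma_v\in\Gamma$ of each $v\in V$, and define the \emph{coordinates} of $x\in D$ by
\[
x_v=\rho(\gamma_v^{-1}x\gamma_v).
\]
Each coordinate is a morphism $D\to G$. An element of a conjugate of $G$ has at most one nontrivial coordinate, so that every $x\in D$ has only finitely many. Replacing $\gamma_v$ by $\gamma_vdk$, with $d\in D$ and $k\in K$, conjugates $x_v$ by $\rho(d)$. Consequently, for every $\gamma\in\Gamma$,
\[
(\gamma x\gamma^{-1})_{\gamma v}\text{ is conjugate to }x_v\text{ in }G.
\]

We can now define a linear preorder on $\Gamma$. Put $x\succ1$ if the image of $x$ in $\Delta$ is $>1$, or if $x\in D$ has a nontrivial coordinate and the one of greatest index is $>1$. These elements are stable under products and, by the last display, under conjugation. Let $\psi\colon\Gamma\to W$ be the associated morphism onto a linearly ordered group. It is injective on $K\times G$ and induces the given order on~$G$.

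The map $\Gamma\to\Delta$ factors through $W$. The preimage in $W$ of $L\subseteq\Delta$ is $\psi(D)\rtimes\psi(L)$. It is relatively convex in $W$, it is orderable, and it has $\psi(L)$ as a retract. So $\psi(L)$ is relatively convex in $W$, and Lemma~\ref{tree} concludes the proof.
\end{proof}

\subsection{The embedding theorem}

\begin{theorem}\label{higman}
A finitely generated group $G$ embeds into a finitely presented orderable group $\Gamma$ if and only if it is orderable and recursively presented. One may then choose $\Gamma$ so that every linear order on $G$ extends to $\Gamma$.
\end{theorem}

\begin{proof}
The conditions are clearly necessary. If they hold, $G$ embeds into a finitely presented group $Q_0$ by \citet{Hig61}. Proposition~\ref{rope}(1) and~(2), applied with $Q=Q_0$, provide a finitely presented group $Q_1$ in which $G$ is relatively convex. Now repeat the construction with $Q=Q_1$ and apply Proposition~\ref{rope}(1) and~(3).
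\end{proof}

\begin{comment}
The automorphisms in Lemma~\ref{cover} are those of \citet{Mil71}, and its statement is modelled on the construction of \citet{Rip82}. The strategy of passing from a finitely presented group with a one-sided order to another one with a two-sided order is that of \citet{BG12}. Their theorem follows anew by applying Theorem~\ref{higman} to the two-generated, recursively presented, orderable group with unsolvable word problem of \citet[Theorem~2]{Dar20}.\eoe
\end{comment}

\section{Forcing positivity by equations}\label{s3}

Our next aim is to write every positive element of a linearly ordered group in the form $p^yq^z$, with $p,q>1$ fixed in an extension. We first order a free product in which these equations hold approximately, and then pass to a limit.

\subsection{Free products of levelled groups}

Let $\Lambda$ be a nonempty linearly ordered set without least element, and let $\infty$ be a new element above it. Let $M$ be the real vector space with basis $(\eps_\lambda)_{\lambda\in\Lambda}$, ordered by the sign of the nonzero coefficient of greatest index. For $m\in M$, let $m_{\geq\lambda}$ be the sum of its terms of index $\geq\lambda$; thus $m_{\geq\infty}=0$.

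An automorphism of $M$ is \emph{monomial} if it has the form $\eps_\lambda\mapsto r_\lambda\eps_{\xi\lambda}$, with $r_\lambda>0$ and $\xi$ an increasing bijection of $\Lambda$. A group that acts monomially preserves the order of $M$, and acts on $\Lambda\cup\{\infty\}$ by fixing $\infty$.

\begin{definition}
A \emph{levelled group} is a linearly ordered group $A$ acting monomially on $M$, in which every $a\neq1$ has a \emph{level} $\lev(a)\in\Lambda\cup\{\infty\}$ and a \emph{symbol} $\sigma(a)\in M$, subject to the following conditions. We set $\sigma(1)=0$ and $A_\lambda=\{1\}\cup\{a\mid\lev(a)\leq\lambda\}$.
\begin{itemize}
\item[(L1)] $\lev(gag^{-1})=g\lev(a)$ and $\sigma(gag^{-1})=g\sigma(a)$ for $g\in A$.
\item[(L2)] $A_\lambda$ is a convex subgroup, and it fixes $\eps_\mu$ for all $\mu\geq\lambda$.
\item[(L3)] The map $a\mapsto\sigma(a)_{\geq\lambda}$ is a morphism on $A_\lambda$.
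\end{itemize}
\end{definition}

Let $\Pi$ be a free product of levelled groups; it acts monomially on $M$. An element $e=\gamma a\gamma^{-1}$, where $\gamma\in\Pi$ and $a\neq1$ lies in a factor, is called \emph{el\-lip\-tic}. We give it the level $\gamma\lev(a)$ and the symbol $\gamma\sigma(a)$. This is unambiguous by (L1), as $e$ determines the factor and the left coset of $\gamma$ modulo it. Every conjugate $B$ of a factor thus becomes a levelled group. Let $\Pi_\lambda$ be the subgroup generated by all the $B_\lambda$, so that $\gamma\Pi_\lambda\gamma^{-1}=\Pi_{\gamma\lambda}$.

\begin{proposition}\label{levels}
\leavevmode
\begin{enumerate}
\item There is a morphism $\chi_\lambda\colon\Pi_\lambda\to M$ such that $\chi_\lambda(e)=\sigma(e)_{\geq\lambda}$ for every elliptic $e$ of level $\leq\lambda$.
\item The subgroups $U_\lambda=\ker\chi_\lambda$ increase with $\lambda$, have trivial intersection, and satisfy $\gamma U_\lambda\gamma^{-1}=U_{\gamma\lambda}$.
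\item There is a linear order on $\Pi$ in which the $U_\lambda$ are convex, and in which $x>1$ whenever $x\in\Pi_\lambda$ and $\chi_\lambda(x)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the tree $T$ whose vertices are the elements $\gamma\in\Pi$ and the cosets $\gamma A$ of the factors, with $\gamma$ joined to each $\gamma A$. The group $\Pi$ acts on it with trivial edge stabilisers. Write $B_{<\lambda}$ and $\Pi_{<\lambda}$ for the unions of the $B_\mu$ and of the $\Pi_\mu$ over $\mu<\lambda$.

\emph{Step 1: the stabiliser of a level.} Let $\Sigma_\lambda$ be the stabiliser of $\lambda$ in $\Pi$. By (L1) and (L2), $B_\lambda$ and $B_{<\lambda}$ are normal convex subgroups of $\Sigma_\lambda\cap B$. By (K), $\Sigma_\lambda$ is the free product of a free group and of groups $\Sigma_\lambda\cap B^j$, where every $B$ is conjugate under $\Sigma_\lambda$ to some $B^j$. Since $sB_\lambda s^{-1}=(sBs^{-1})_\lambda$ for $s\in\Sigma_\lambda$, the subgroup $\Pi_\lambda$ is the normal closure in $\Sigma_\lambda$ of the $B^j_\lambda$. Therefore $\Sigma_\lambda/\Pi_\lambda$ is the free product of a free group and of the quotients $(\Sigma_\lambda\cap B^j)/B^j_\lambda$. It follows that
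\begin{equation}\label{meet}
\Pi_\lambda\cap B=B_\lambda\quad\text{for every }B.
\end{equation}
In the same way, $\Sigma_\lambda/\Pi_{<\lambda}$ is a free product of orderable groups, and is orderable by~(V). Choose a linear order on it for one $\lambda$ in each $\Pi$-orbit, and transport it by conjugation to the rest of the orbit. The transport is unambiguous because the order is invariant under conjugation by $\Sigma_\lambda$.

\emph{Step 2: the morphisms.} By \eqref{meet}, the vertex stabilisers of $\Pi_\lambda$ are trivial or of the form $B_\lambda$, and they generate it. By (K), $\Pi_\lambda\backslash T$ is a tree and $\Pi_\lambda$ is the free product of representatives of the $B_\lambda$ up to conjugacy. Define $\chi_\lambda$ on these representatives by (L3). As $\Pi_\lambda$ fixes $\eps_\mu$ for $\mu\geq\lambda$, conjugating $e$ by an element of $\Pi_\lambda$ does not change $\sigma(e)_{\geq\lambda}$. This proves~(1). Evaluating on elliptic elements, we obtain
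\begin{equation}\label{compat}
\chi_{\gamma\mu}(\gamma x\gamma^{-1})=\gamma\chi_\mu(x),\qquad
\chi_\lambda(x)=\chi_\mu(x)_{\geq\lambda}\qquad(x\in\Pi_\mu,\ \mu\leq\lambda).
\end{equation}

\emph{Step 3: for every $x\neq1$ there is a least $\lambda$ with $x\in\Pi_\lambda$.} We argue by induction on the length of the reduced form $x=a_1\cdots a_n$. Put
\[
e_j=(a_1\cdots a_{j-1})\,a_j\,(a_1\cdots a_{j-1})^{-1}.
\]
If $x\in\Pi_\lambda$, the path from the vertex $1$ to the vertex $x$ projects to a closed path in the tree $\Pi_\lambda\backslash T$, so that this projection backtracks. It cannot do so at a vertex $\gamma\in\Pi$, whose stabiliser is trivial. It does so at a coset vertex, and this means that some $e_j$ lies in $\Pi_\lambda$. By \eqref{meet}, $\lev(e_j)\leq\lambda$.

Now let $e$ have the least level among $e_1,\dots,e_n$. We have shown that $x\in\Pi_\lambda$ if and only if $\lev(e)\leq\lambda$ and $e^{-1}x\in\Pi_\lambda$. The element $e^{-1}x$ arises from $x$ by deleting one letter, which completes the induction. We call the least $\lambda$ the level of $x$. As $\Lambda$ has no least element, the $\Pi_\lambda$ have trivial intersection, and (2) follows from~\eqref{compat}.

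\emph{Step 4: the order.} Let $x\neq1$ have level $\lambda$. Call $x$ positive if $\chi_\lambda(x)>0$, or if $\chi_\lambda(x)=0$ and the image of $x$ in $\Sigma_\lambda/\Pi_{<\lambda}$ is $>1$. Exactly one of $x$ and $x^{-1}$ is positive, and conjugation preserves positivity. By \eqref{compat}, an element $x\in\Pi_\lambda$ with $\chi_\lambda(x)>0$ is positive whatever its level. Hence $\chi_\lambda(x)\geq0$ for every positive $x\in\Pi_\lambda$.

Let $x,y$ be positive, and let $\lambda$ be the greater of their levels. If one of $\chi_\lambda(x),\chi_\lambda(y)$ is nonzero, then $\chi_\lambda(xy)>0$. Otherwise the images of $x$ and $y$ in $\Sigma_\lambda/\Pi_{<\lambda}$ are $\geq1$ and one of them is $>1$. In both cases $xy$ is positive. We have therefore defined a linear order.

Finally, let $x\notin U_\lambda$ be positive and let $u\in U_\lambda$. If $x\in\Pi_\lambda$, then $\chi_\lambda(xu)=\chi_\lambda(x)>0$. If $x$ has level $\nu>\lambda$, then $x$ and $xu$ have the same image under $\chi_\nu$ and in $\Sigma_\nu/\Pi_{<\nu}$. So $xu>1$, and $U_\lambda$ is convex.
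\end{proof}

\subsection{Conjugating by a limit}

A sequence in $\Lambda$ \emph{tends to $-\infty$} if it is eventually below each element of $\Lambda$.

\begin{lemma}\label{limit}
The linearly ordered group $\Pi$ has a linearly ordered extension $H$ with the following property. Let $u,v\in\Pi$ and $\mu\in\Lambda$. If $u^{-1}v\in U_\mu$, and if both $u^{-n}\mu$ and $v^{-n}\mu$ tend to $-\infty$, then $u$ and $v$ are conjugate in $H$.
\end{lemma}

\begin{proof}
Let $\Pi^*$ be the ultrapower of $\Pi$ for a nonprincipal ultrafilter on $\NN$. The intersection $U$ of the subgroups $U_\lambda^*$, $\lambda\in\Lambda$, is convex, is normalised by $\Pi$, and meets $\Pi$ trivially. Let $H$ be the quotient by $U$ of its normaliser in $\Pi^*$.

Put $f=u^{-1}v$ and $y_n=u^{-n}v^n$. Then
\[
y_{n+1}y_n^{-1}=u^{-n}fu^n\in U_{u^{-n}\mu},\qquad
y_n^{-1}y_{n+1}=v^{-n}fv^n\in U_{v^{-n}\mu}.
\]
Let $y\in\Pi^*$ be the class of $(y_n)$. For each $\lambda\in\Lambda$, these formulas give an $m$ such that $y\in U_\lambda^*y_m$ and $y\in y_mU_\lambda^*$. As $y_m$ normalises $U$, both $yUy^{-1}$ and $y^{-1}Uy$ lie in $U_\lambda^*$. So $y$ normalises $U$. Since $u^{-1}y_nv=y_{n+1}$, we have $u^{-1}yvy^{-1}\in U$, that is, $u=yvy^{-1}$ in $H$.
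\end{proof}

\subsection{Two conjugacy classes suffice}

\begin{theorem}\label{twoclasses}
Every countable linearly ordered group $G$ has a linearly ordered extension $H$, with elements $p,q>1$, such that every $a>1$ of $G$ equals $p^yq^z$ for some $y,z\in H$.
\end{theorem}

\begin{proof}
We may assume that $G\neq1$.

\emph{The set of levels.} For $g\neq1$, let $[g]$ be the convex subgroup generated by $g$. These subgroups form a countable chain $\mathcal C$, on which $G$ acts by $g\cdot c=gcg^{-1}$. By Hölder's theorem, each $c\in\mathcal C$ has an order-preserving morphism $h_c\colon c\to\RR$ whose kernel $c'$ is the greatest proper convex subgroup of $c$, and $h_c$ is unique up to a positive factor. Hence there are numbers $m(g,c)>0$ with
\[
h_{g\cdot c}(gxg^{-1})=m(g,c)\,h_c(x)\qquad(x\in c).
\]
If $g\in c$, then $g\cdot c=c$ and $m(g,c)=1$.

Let $\Lambda=\mathcal C\times\QQ$, ordered lexicographically. It is countable, dense, and without endpoints. Write $c^-=(c,0)$ and $c^+=(c,1)$. We make $G$ a levelled group by
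\[
g\,\eps_{(c,r)}=m(g,c)\,\eps_{(g\cdot c,r)},\qquad\lev(g)=[g]^-,\qquad\sigma(g)=h_{[g]}(g)\,\eps_{[g]^+}.
\]
Condition (L1) is the definition of $m$. For $\lambda=(c,r)$, the subgroup $G_\lambda$ is $c$ if $r\geq0$ and $c'$ if $r<0$, which gives (L2). The map in (L3) is $h_c(\cdot)\eps_{c^+}$ if $0\leq r\leq1$ and is zero otherwise.

\emph{Descents.} Call an increasing bijection $\delta$ of $\Lambda$ a \emph{descent from $\lambda$} if it fixes all points $\geq\lambda$ and if $\delta^n\mu$ tends to $-\infty$ for every $\mu<\lambda$. Descents exist because $(-\infty,\lambda)$ is isomorphic to $\QQ$. Fix $\lambda_0<\lambda_1$ in $\Lambda$ and a descent $\delta_0$ from~$\lambda_1$.

Let $a>1$ in $G$ and $c=[a]$. Take a descent $\delta$ from $c^+$, and let $\delta_a$ be the pointwise minimum of $\delta$ and $a\delta$. The increasing bijections $\delta_a$ and $a^{-1}\delta_a$ lie below $\delta$ and fix all points $\geq c^+$. Hence both are descents from $c^+$.

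There is an increasing bijection $\xi_a$ of $\Lambda$ such that
\[
\xi_a\delta_0\xi_a^{-1}=\delta_a,\qquad\xi_a\lambda_0=c^-,\qquad\xi_a\lambda_1=c^+.
\]
Indeed, the intervals $[\delta_0\lambda_0,\lambda_0)$ and $[\delta_ac^-,c^-)$ are isomorphic, and they are fundamental domains for $\delta_0$ below $\lambda_1$ and for $\delta_a$ below $c^+$. Extend an isomorphism between them equivariantly, and complete it by an isomorphism $[\lambda_1,\infty)\to[c^+,\infty)$.

\emph{The free product.} Let $\Pi$ be the free product of $G$ and of the following three levelled groups, for which (L1)--(L3) are immediate.
\begin{itemize}
\item An infinite cyclic group $\langle p\rangle$, with $p\eps_\lambda=\eps_{\delta_0\lambda}$, $\lev(p^n)=\lambda_1$, and $\sigma(p^n)=n\eps_{\lambda_1}$.
\item An infinite cyclic group $\langle b\rangle$ acting trivially, with $\lev(b^n)=\lambda_0$ and $\sigma(b^n)=2n\eps_{\lambda_1}$.
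\item A free group on letters $x_a$, one for each $a>1$ in $G$, with any linear order and with $x_a\eps_\lambda=\frac12h_{[a]}(a)\,\eps_{\xi_a\lambda}$. All its levels are $\infty$ and all its symbols are~$0$.
\end{itemize}
Order $\Pi$ by Proposition~\ref{levels}. For $g>1$ in $G$ we have $\chi_{[g]^-}(g)=\sigma(g)>0$, so that this order extends that of $G$. Put $q=p^{-1}b$. Then $\chi_{\lambda_1}(p)=\chi_{\lambda_1}(q)=\eps_{\lambda_1}$, and so $p,q>1$.

\emph{The equations.} Let $a>1$ and $c=[a]$, and put $p_a=x_apx_a^{-1}$ and $b_a=x_abx_a^{-1}$. The elements $a$ and $b_a$ both have level $c^-$ and symbol $h_c(a)\eps_{c^+}$. Hence the elements
\[
u=p_a^{-1}a,\qquad v=p_a^{-1}b_a=x_aqx_a^{-1}
\]
satisfy $u^{-1}v=a^{-1}b_a\in U_{c^-}$. Moreover, $u^{-1}$ and $v^{-1}$ act on $\Lambda$ as the descents $a^{-1}\delta_a$ and $\delta_a$ from $c^+$. In the extension $H$ of Lemma~\ref{limit}, $u$ is therefore conjugate to $v$, and so to $q$. As $a=p_au$, the proof is complete.
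\end{proof}

\begin{comment}
Reading the sign of an element at one end of its support is the device of \citet{Che52}; \citet{DM23} use it to construct linear orders on free groups. The group $H$ of Lemma~\ref{limit} stands in for the Cauchy completion studied by \citet{Ban57}. In our proof, the symbol of $a$ is placed strictly above its level. This is what allows $p_a$ to push $a^{-1}b_a$ towards $1$, although $p_a$ is smaller than $a$.\eoe
\end{comment}

\section{Prescribing the linear orders that extend}\label{s4}

\subsection{Reduction to two generators}

For a linearly ordered group $H$, consider the functions $\ZZ\to H$ with support bounded below. Let $H^\dagger$ be their semidirect product with $\langle t\rangle$, where $(tft^{-1})(n)=f(n-1)$. Order it first by the exponent of $t$, and then by the value at the least point of the support. The functions supported at $0$ form an ordered copy of $H$.

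The next lemma is a uniform version of a construction of \citet{Neu60}.

\begin{lemma}\label{twogen}
Let $(h_n)_{n\geq1}$ be a sequence in a linearly ordered group $H$. In some linearly ordered extension of $H$, there are elements $f,\tau$ such that
\begin{equation}\label{words}
h_n=\bigl[\tau^{-2^n}f\tau^{2^n},\ \tau^{-1}f\tau\bigr]\qquad(n\geq1).
\end{equation}
\end{lemma}

\begin{proof}
Let $k_n\in H^\dagger$ take the value $h_n$ on $\NN=\{0,1,\dots\}$ and $1$ elsewhere, so that $[k_n,t]=h_n$. In $H^{\dagger\dagger}$, let $\tau$ be the new shift, and let $f(1)=t$, $f(2^n)=k_n$ for $n\geq1$, and $f=1$ elsewhere. For $n\geq1$, the equation $2^i-2^n=2^j-1$ forces $i=n$ and $j=0$. So the supports of the two functions in \eqref{words} meet only at $0$, where the commutator takes the value $[k_n,t]$.
\end{proof}

\subsection{The main theorem}

\begin{definition}
A set $X$ of linear orders on a recursively presented group is \emph{recursively axiomatised} if there is a recursively enumerable set $\mathcal A$ of finite lists of words such that $X$ consists of the linear orders for which every list in $\mathcal A$ has a member $>1$.
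\end{definition}

\begin{theorem}\label{main}
Let $G$ be a recursively presented group and $X$ a nonempty recursively axiomatised set of linear orders on $G$. There are a finitely presented orderable group $\Gamma\supseteq G$ and elements $p,q\in\Gamma$ such that a linear order on $G$ belongs to $X$ if and only if it extends to a linear order on $\Gamma$ with $p,q>1$.
\end{theorem}

\begin{proof}
Add to the presentation of $G$ two generators $p,q$ and, for every finite list $A=(a_1,\dots,a_k)$ of words, generators $x_{A,1},\dots,x_{A,k},y_A,z_A$. For $A\in\mathcal A$, impose the relation
\begin{equation}\label{clause}
a_1^{x_{A,1}}\cdots a_k^{x_{A,k}}=p^{y_A}q^{z_A}.
\end{equation}
Enumerate all the generators as $h_1,h_2,\dots$, add two more generators $f,\tau$, and impose the relations \eqref{words}. This defines a recursively presented group $G_1$, which is generated by $f$ and $\tau$.

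Endow $G$ with an order in $X$. For each $A\in\mathcal A$, choose an $i$ with $a_i>1$, interpret $x_{A,i}$ as $t\in G^\dagger$, and interpret the other $x_{A,j}$ as $1$. The left-hand side of \eqref{clause} is then $>1$, because its first nontrivial value is $a_i$, taken at $-1$. Theorem~\ref{twoclasses}, applied to the countable group $\langle G,t\rangle$, provides $p,q>1$ and the $y_A,z_A$. Interpret the unused generators as $1$, and obtain $f,\tau$ from Lemma~\ref{twogen}. We have thus constructed a linear preorder on $G_1$ that induces the given order on $G$ and satisfies $p,q\succ1$.

By Lemma~\ref{natural}, $G_1^\natural$ is orderable and recursively presented, and each of these preorders is refined by a linear order on it. Since $X\neq\emptyset$, the group $G$ embeds into $G_1^\natural$. Let $\Gamma\supseteq G_1^\natural$ be given by Theorem~\ref{higman}. Then every order in $X$ extends to $\Gamma$ with $p,q>1$. Conversely, if $p,q>1$ in a linear order on $\Gamma$, then \eqref{clause} forces some $a_i$ to be $>1$.
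\end{proof}

\begin{remark}
If $G$ is finitely generated with solvable word problem, the hypothesis on $X$ is also necessary. Given $\Gamma,p,q$, let $\mathcal A$ consist of the lists of nontrivial elements of $G$ that cannot all be $\prec1$ in a linear preorder on $\Gamma$ with $p,q\succ1$. This set is recursively enumerable by the completeness theorem. If a linear order on $G$ satisfies $\mathcal A$, compactness extends it to such a preorder, which may then be refined to a linear order on $\Gamma$.\eoe
\end{remark}

\subsection{A universal group and a criterion for decidability}

\begin{corollary}
There is a finitely presented orderable group $U$ such that every recursively presented orderable group has an embedding into $U$ along which all its linear orders extend.
\end{corollary}

\begin{proof}
Let $G$ be the free product of the groups given by an effective list of all finite presentations. Each factor is a retract of $G$. By Lemma~\ref{natural}, every orderable factor therefore embeds into $G^\natural$, and its linear orders extend. Theorem~\ref{main} with $\mathcal A=\emptyset$, applied to $G^\natural$, gives $U$. The same theorem embeds every recursively presented orderable group, with all its linear orders, into one of the factors.
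\end{proof}

\begin{corollary}
A linear order on a finitely generated group $G$ is decidable if and only if $G$ embeds into a finitely presented orderable group in which $\{g\in G\mid g>1\}$ is the intersection of $G$ with a product of two conjugacy classes.
\end{corollary}

\begin{proof}
If the order is decidable, apply Theorem~\ref{main} to the lists $(a)$ with $a>1$. By \eqref{clause}, each such $a$ has the form $p^yq^z$. Conversely, these products are $>1$ in an extension of the order. For the other implication, the words representing elements $>1$, $<1$, and $=1$ form three recursively enumerable sets that partition the set of words.
\end{proof}

\section{The $\ell$-groups generated by finitely presented ordered groups}\label{s5}

\subsection{The finest regular entailment relation}

An $\ell$-group is \emph{regular}, or representable, if it satisfies $xa\wedge by\leq xb\vee ay$. Equivalently, its morphisms to linearly ordered groups separate its elements \citep[Satz~13]{Lor50}. Presentations of regular $\ell$-groups are understood within this variety.

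An ordered group $\Gamma$ is \emph{finitely presented} if it is so as a group and if its positive cone is generated, as a monoid, by finitely many conjugacy classes. Its \emph{Lorenzen group} $\Lor(\Gamma)$, the regular $\ell$-group that it freely generates, is then finitely presented. For nonempty finite subsets $A,B$ of $\Gamma$, write $A\vdash_\Gamma B$ if $\bigwedge A\leq\bigvee B$ in $\Lor(\Gamma)$. This is the finest regular entailment relation for $\Gamma$ in the sense of \citet{CLN19,CLN21}.

For a set $X$ of linear preorders, write $A\vdash_XB$ if $\min A\preccurlyeq\max B$ in each of them. Note that
\begin{equation}\label{onesided}
A\vdash_XB\iff1\vdash_XA^{-1}B.
\end{equation}
By Lorenzen's theorem, $\vdash_\Gamma$ is $\vdash_X$ for the set $X$ of \emph{allowable} linear preorders, those in which $x\geq1$ implies $x\succcurlyeq1$. Lexicographic products of allowable preorders are allowable.

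\begin{lemma}\label{restrict}
In Theorem~\ref{main}, order $\Gamma$ by the cone generated by the conjugates of $p$ and $q$. Then $\vdash_\Gamma$ restricts to $\vdash_X$ on $G$.
\end{lemma}

\begin{proof}
There is a linear order on $\Gamma$ with $p,q>1$. By a lexicographic product, it refines every allowable preorder to a linear order with $p,q>1$. A refinement preserves the strict inequality $\min A\succ\max B$. So these linear orders suffice to compute $\vdash_\Gamma$, and their restrictions form $X$.
\end{proof}

\begin{theorem}\label{entail}
Let $G$ be a finitely generated group with solvable word problem. Let $\vdash$ be a relation between its nonempty finite subsets such that $a\vdash b$ and $b\vdash a$ imply $a=b$. The following are equivalent.
\begin{enumerate}
\item The relation $\vdash$ is the restriction of $\vdash_\Gamma$ for a finitely presented ordered group $\Gamma\supseteq G$.
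\item The relation $\vdash$ is recursively enumerable and equals $\vdash_X$ for a nonempty set $X$ of linear orders on $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$. The inequalities of the finitely presented $\ell$-group $\Lor(\Gamma)$ can be enumerated. By the hypothesis on $\vdash$, the kernel of the lexicographic product of all allowable preorders meets $G$ trivially. Hence every allowable preorder has an allowable refinement that restricts to a linear order on $G$. Take for $X$ the set of these restrictions.

$(2)\Rightarrow(1)$. The lists $A$ of nontrivial elements with $1\vdash A$ form a recursively enumerable set, which axiomatises a set $X'\supseteq X$ of linear orders. By \eqref{onesided}, $\vdash_{X'}$ equals $\vdash$. Apply Lemma~\ref{restrict} to $X'$.
\end{proof}

\subsection{The $\ell$-subgroups of finitely presented regular $\ell$-groups}

In an $\ell$-group $H$, put $|g|=g\vee g^{-1}$. The \emph{polar} of $g$ is
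\[
g^\perp=\{h\in H\mid|g|\wedge|h|=1\}.
\]
We use the following facts on the minimal prime subgroups $\mathfrak p$ of a nontrivial regular $\ell$-group $H$ \citep[see][Chapters~1 and~4]{AF88}. They are normal, the quotients $H/\mathfrak p$ are linearly ordered, their intersection is trivial, and $g\in\mathfrak p$ holds if and only if $g^\perp\not\subseteq\mathfrak p$.

\begin{theorem}\label{polars}
Let $H$ be a regular $\ell$-group generated by a finite set, and let $G$ be the subgroup generated by this set. If $H$ embeds into a finitely presented regular $\ell$-group, then the set of polars $\{g^\perp\mid g\in G\}$ is finite. If $H$ has solvable word problem, the converse holds.
\end{theorem}

\begin{proof}
\emph{The condition is necessary.} Let $H\subseteq L$, with $L$ finitely presented. Write the relators of $L$ and the generators of $G$ as joins of meets of group words in the generators of $L$. Let $W$ be the finite set consisting of these words and $1$. An $\ell$-morphism from $L$ to a linearly ordered group induces a linear preorder on the set $W$, which we call its \emph{type}. There are finitely many types.

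Let $\varphi\colon L\to T$ and $\varphi'\colon L\to T'$ have the same type. Order $T\times T'$ lexicographically, and send each generator $z$ of $L$ to $(\varphi(z),\varphi'(z))$. The preorder induced on $W$ is again the same, so that each of our joins of meets selects the same word in all three groups. Hence the relations of $L$ are satisfied, and we obtain an $\ell$-morphism $\varphi''\colon L\to T\times T'$. Its first component is $\varphi$, and $\varphi''(g)=(\varphi(g),\varphi'(g))$ for $g\in G$.

Let $g\in G$ and $h\in H$. We claim that $|g|\wedge|h|\neq1$ if and only if there are $\varphi,\varphi'$ of the same type with $\varphi(h)\neq1$ and $\varphi'(g)\neq1$. In one direction, regularity provides a suitable $\varphi=\varphi'$. In the other, $\varphi''$ kills neither $g$ nor $h$, and its target is linearly ordered. So $g^\perp$ depends only on the set of types of the morphisms that do not kill $g$.

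\emph{The condition is sufficient.} We may assume that $H\neq1$. Partition $G$ into finitely many classes according to the polar. Finitely many elements $h\in H$ suffice to tell these polars apart, and $|g|\wedge|h|=1$ is decidable; so each class is decidable. For a minimal prime $\mathfrak p$, the normal subgroup $\mathfrak p\cap G$ is a union of classes. There are therefore only finitely many such subgroups $N_1,\dots,N_r$, and each $G/N_i$ has solvable word problem.

Consider the lists $(a_1,\dots,a_k)$ in $G\setminus N_i$ such that
\begin{equation}\label{join}
1\leq a_1\vee\dots\vee a_k
\end{equation}
holds in $H$. They recursively axiomatise a set $X_i$ of linear orders on $G/N_i$. This set contains the order induced by $H/\mathfrak p$ whenever $\mathfrak p\cap G=N_i$. Consequently, for arbitrary $a_1,\dots,a_k\in G$, the inequality \eqref{join} holds in $H$ if and only if it holds in every order of every $X_i$.

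Let $\Gamma_i\supseteq G/N_i$ be the ordered group of Lemma~\ref{restrict} for $X_i$. Then \eqref{join} holds in $H$ if and only if it holds in
\[
L=\Lor(\Gamma_1)\times\dots\times\Lor(\Gamma_r).
\]
In every $\ell$-group, an equation $w=1$ is equivalent to $1\leq w\wedge w^{-1}$, and hence to finitely many inequalities \eqref{join} that depend only on the term $w$. So the morphism $G\to L$ extends to an embedding $H\to L$.

It remains to see that $L$ is finitely presented. Join the presentations of its factors, and add $|y|\wedge|z|=1$ for generators $y,z$ of different factors. The resulting regular $\ell$-group maps onto $L$. Each of its morphisms to a linearly ordered group kills the generators of all factors but at most one, and so factors through $L$. By regularity, the map onto $L$ is injective.
\end{proof}

\begin{example}
Let $H$ be the $\ell$-subgroup of $\ZZ^\NN$, written additively, generated by $e=(1,1,1,\dots)$ and $d=(0,1,2,\dots)$. Each term evaluates effectively to an eventually affine sequence, so that the word problem is solvable. The indicator function of $\{m\}$ is $(e-|d-me|)\vee0\in H$, and it lies in $(d-ne)^\perp$ only for $m=n$. These polars are therefore distinct, and $H$ embeds into no finitely presented regular $\ell$-group. By contrast, the theorem of \citet{Gla06} embeds it into a finitely presented member of the variety of all $\ell$-groups.\eoe
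\end{example}

\begin{thebibliography}{99}

\bibitem[Anderson and Feil(1988)]{AF88}
M.~Anderson and T.~Feil. \emph{Lattice-ordered groups: an introduction}. Reidel, Dordrecht, 1988.

\bibitem[Antol\'in et al.(2018)]{ADS18}
Y.~Antol\'in, W.~Dicks, and Z.~\v{S}uni\'c. Left relatively convex subgroups. In \emph{Topological methods in group theory}, London Math. Soc. Lecture Note Ser. 451. Cambridge University Press, 2018.

\bibitem[Banaschewski(1957)]{Ban57}
B.~Banaschewski. \"Uber die Vervollst\"andigung geordneter Gruppen. \emph{Math. Nachr.} 16:51--71, 1957.

\bibitem[Bergman(1990)]{Ber90}
G.~M. Bergman. Ordering coproducts of groups and semigroups. \emph{J. Algebra} 133:313--339, 1990.

\bibitem[Bludov and Glass(2009)]{BG09}
V.~V. Bludov and A.~M.~W. Glass. Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup. \emph{Proc. London Math. Soc. (3)} 99:585--608, 2009.

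\bibitem[Bludov and Glass(2012)]{BG12}
V.~V. Bludov and A.~M.~W. Glass. A finitely presented orderable group with insoluble word problem. \emph{Bull. London Math. Soc.} 44, 2012. arXiv:1008.0507.

\bibitem[Bludov et al.(2009)]{BGKM09}
V.~V. Bludov, A.~M.~W. Glass, V.~M. Kopytov, and N.~Ya. Medvedev. Unsolved problems in ordered and orderable groups. arXiv:0906.2621, 2009.

\bibitem[Chehata(1952)]{Che52}
C.~G. Chehata. An algebraically simple ordered group. \emph{Proc. London Math. Soc. (3)} 2:183--197, 1952.

\bibitem[Coquand et al.(2019)]{CLN19}
T.~Coquand, H.~Lombardi, and S.~Neuwirth. Lattice-ordered groups generated by an ordered group and regular systems of ideals. \emph{Rocky Mountain J. Math.} 49, 2019.

\bibitem[Coquand et al.(2021)]{CLN21}
T.~Coquand, H.~Lombardi, and S.~Neuwirth. Regular entailment relations. In \emph{Paul Lorenzen: mathematician and logician}. Springer, 2021. arXiv:1912.09480.

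\bibitem[Darbinyan(2020)]{Dar20}
A.~Darbinyan. Computability, orders, and solvable groups. \emph{J. Symb. Log.} 85, 2020. arXiv:1909.05720.

\bibitem[Dovhyi and Muliarchyk(2023)]{DM23}
S.~Dovhyi and K.~Muliarchyk. On the topology of the space of bi-orderings of a free group on two generators. \emph{Groups Geom. Dyn.} 17, 2023.

\bibitem[Glass(2006)]{Gla06}
A.~M.~W. Glass. Sublattice subgroups of finitely presented lattice-ordered groups. \emph{J. Algebra} 301:509--530, 2006.

\bibitem[Higman(1961)]{Hig61}
G.~Higman. Subgroups of finitely presented groups. \emph{Proc. Roy. Soc. London Ser. A} 262:455--475, 1961.

\bibitem[Lorenzen(1950)]{Lor50}
P.~Lorenzen. \"Uber halbgeordnete Gruppen. \emph{Math. Z.} 52:483--526, 1950.

\bibitem[Lorenzen(1953)]{Lor53}
P.~Lorenzen. Die Erweiterung halbgeordneter Gruppen zu Verbandsgruppen. \emph{Math. Z.} 58:15--24, 1953.

\bibitem[Magnus et al.(1966)]{MKS66}
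W.~Magnus, A.~Karrass, and D.~Solitar. \emph{Combinatorial group theory}. Interscience, New York, 1966.

\bibitem[Miller(1971)]{Mil71}
C.~F. Miller III. \emph{On group-theoretic decision problems and their classification}. Ann. of Math. Studies 68. Princeton University Press, 1971.

\bibitem[Neumann(1960)]{Neu60}
B.~H. Neumann. Embedding theorems for ordered groups. \emph{J. London Math. Soc.} 35:503--512, 1960.

\bibitem[Rips(1982)]{Rip82}
E.~Rips. Subgroups of small cancellation groups. \emph{Bull. London Math. Soc.} 14:45--47, 1982.

\bibitem[Serre(1980)]{Ser80}
J.-P. Serre. \emph{Trees}. Springer, Berlin, 1980.

\bibitem[Vinogradov(1949)]{Vin49}
A.~A. Vinogradov. On the free product of ordered groups. \emph{Mat. Sbornik N.S.} 25(67):163--168, 1949.

\end{thebibliography}
\end{document}
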